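\documentclass[a4paper,oneside,12pt]{amsart}

\usepackage[english]{babel}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\usepackage[shortlabels]{enumitem}
\setlist[itemize]{leftmargin=25pt}
\setlist[enumerate]{leftmargin=25pt}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\BMO}{BMO}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
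\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\bbf}{\mathbf{f}}
\newcommand{\bbg}{\mathbf{g}}
\newcommand{\bbh}{\mathbf{h}}
\newcommand{\wt}{\widetilde}

\allowdisplaybreaks

\begin{document}

\title[The two-weight problem for commutators]{The two-weight problem for iterated commutators and for matrix measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the weights $\mu,\lambda$ and the symbols $b$ for which the iterated commutator of $b$ with the Hilbert, Beurling or vector Riesz transform is bounded from $L^2(\mu)$ to $L^2(\lambda)$. No Muckenhoupt, doubling or bump condition is imposed. Uniformly in the weights, the norm is comparable to a joint $A_2$ constant plus two testing constants. The test functions are polynomials of fixed degree in $x$ and $\overline{b(x)}$, restricted to cubes.

These results follow from two-weight testing theorems for matrix-valued measures. In particular, we show that the Nazarov--Treil--Volberg conjecture for the Hilbert transform holds for matrix measures. In the scalar case this gives a short proof of the theorem of Lacey, Sawyer, Shen and Uriarte-Tuero.
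\end{abstract}

\maketitle

\section{Introduction}
Let $T$ be a singular integral on $\R^n$ with kernel $K$, let $b$ be a complex-valued function and let $m\in\N$. We study the iterated commutator
$$T_b^mf(x):=\text{p.v.}\int_{\R^n}\big(b(x)-b(y)\big)^mK(x,y)f(y)\dd y,$$
and ask for which weights $\mu,\lambda$ and symbols $b$ one has
\begin{equation}\label{problem}
\|T_b^mf\|_{L^2(\lambda)}\le C\,\|f\|_{L^2(\mu)}.
\end{equation}
Set $\sigma:=\mu^{-1}$. We only assume that $\sigma$ and $\lambda$ are positive almost everywhere and that $(1+|b|^{2m})(\sigma+\lambda)$ is locally integrable. Then $b^kf$ is integrable for all $k\le m$ and all compactly supported $f\in L^2(\mu)$, and \eqref{problem} is understood for such $f$.

Earlier work on this question falls into three groups.
\begin{itemize}
\item For $\mu,\lambda\in A_2$ the answer is $b\in\BMO_\nu$, where $\nu=(\mu/\lambda)^{1/2m}$. This line of research starts with Bloom \cite{Blo85} and continues in \cite{HLW17,Hyt21,LOR17,LOR19}. Lerner, Lorist and Ombrosi \cite{LLO} obtained quantitative upper bounds for a large class of operators and exponents. The constants in this theory depend on $[\mu]_{A_2}$ and $[\lambda]_{A_2}$.
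\item For general weights there are sufficient conditions of bump type, see \cite{CLM26,CM12,IPT22,LOR21}. The closest result to a characterization is due to Isralowitz, Pott and Treil \cite{IPT22}. They showed, for $m=1$ and the Riesz transforms, that the constant \eqref{Ab} below must be finite, and that a bumped version of this condition is sufficient.
\item For $m=0$, \eqref{problem} is the classical two-weight problem. For the Hilbert transform, the testing characterization conjectured by Nazarov, Treil and Volberg (see \cite{Vol03}) was proved by Lacey, Sawyer, Shen and Uriarte-Tuero \cite{LSSU14} and Lacey \cite{La14}, and extended to common point masses by Hyt\"onen \cite{Hyt18}. In higher dimensions there are testing theorems under energy, dimension or doubling assumptions, see \cite{ASU23,LW,SSU16}.
\end{itemize}
If $b=\chi_E$, then $T_b^m=\chi_ET\chi_{E^c}+(-1)^m\chi_{E^c}T\chi_E$. So \eqref{problem} contains the two-weight problem for $T$ with disjointly supported weights, and one should expect testing conditions in the answer. To our knowledge, no characterization for general weights has been available for any $m\ge1$, even for the Hilbert transform. We give one in every dimension and for every $m$.

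Define the joint $A_2$ constant
\begin{equation}\label{Ab}
\mc A:=\sup_Q\Big(\frac1{|Q|^2}\int_Q\int_Q|b(x)-b(y)|^{2m}\lambda(x)\sigma(y)\dd x\dd y\Big)^{1/2}.
\end{equation}
Let $T^t$ have kernel $K(y,x)$, and let $\mf T$ and $\mf T_*$ be the best constants in
\begin{equation}\label{testb}
\begin{aligned}
\int_{3Q}|T_b^m(\varphi\sigma\chi_Q)|^2\lambda&\le\mf T^2\int_Q|\varphi|^2\sigma,\\
\int_{3Q}|(T^t)_b^m(\varphi\lambda\chi_Q)|^2\sigma&\le\mf T_*^2\int_Q|\varphi|^2\lambda.
\end{aligned}
\end{equation}
Here $Q$ runs over all cubes, and $\varphi$ runs over the finite-dimensional space spanned by $x^\alpha\,\overline{b(x)}{}^{\,k}$ with $|\alpha|\le n$ and $0\le k\le m$.

Smooth and elliptic singular integrals are defined in Subsection \ref{subs:sio}. The Hilbert transform, the Beurling transform and the vector of Riesz transforms have both properties.

\begin{theorem}\label{main1}
Let $T$ be a smooth singular integral on $\R^n$. Then
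$$\|T_b^m\|_{L^2(\mu)\to L^2(\lambda)}\lesssim\mc A+\mf T+\mf T_*.$$
If $T$ is elliptic, the two sides are comparable. The implicit constants depend only on $n$, $m$ and $K$.
\end{theorem}

For the Hilbert transform $H$, neither the powers of $x$ nor the tripling is needed once $\mc A$ is replaced by its Poisson version. For $\operatorname{Im}z>0$ write $P_z(x):=\operatorname{Im}z/|x-z|^2$, and set
$$\mc A_P:=\sup_z\Big(\int_\R\int_\R|b(x)-b(y)|^{2m}P_z(x)P_z(y)\lambda(x)\sigma(y)\dd x\dd y\Big)^{1/2}.$$

\begin{theorem}\label{main2}
Let $\mf H$ and $\mf H_*$ be the best constants in
$$\int_I|H_b^m(\varphi\sigma\chi_I)|^2\lambda\le\mf H^2\int_I|\varphi|^2\sigma,\qquad
\int_I|H_b^m(\varphi\lambda\chi_I)|^2\sigma\le\mf H_*^2\int_I|\varphi|^2\lambda,$$
where $I$ is an interval and $\varphi\in\operatorname{span}\{1,\bar b,\dots,\bar b^m\}$. Then, with constants depending only on $m$,
$$\|H_b^m\|_{L^2(\mu)\to L^2(\lambda)}\eqsim\mc A_P+\mf H+\mf H_*.$$
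\end{theorem}

The factor $(b(x)-b(y))^m$ is the inner product of a vector depending on $x$ with a vector depending on $y$. Hence \eqref{problem} is a two-weight inequality for $T$ itself, with matrix weights of rank one; a related use of matrix weights appears in \cite{IPT22}. Our main task is therefore to prove testing theorems for matrix measures, namely Theorems \ref{matrixT} and \ref{matrixH}. The second of these is the exact matrix analogue of the theorem of \cite{La14,LSSU14}. Such a result was known for well localized dyadic operators, by Bickel, Culiuc, Treil and Wick \cite{BCTW19}. The scalar proof for $H$ uses the monotonicity of the kernel together with the positivity of the weights, and this positivity is lost in the matrix case. Our arguments use neither energy conditions nor stopping times.

The proofs have four steps.
\begin{enumerate}[(1)]
\item In Section \ref{sec:embed} we put the method behind the matrix Carleson embedding theorem of Culiuc and Treil \cite{CT19} into an abstract form.
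\item In Section \ref{sec:general} we treat smooth kernels. The new device is a least squares approximation of $f$ which also sees the ancestors of a cube, with geometrically decreasing weights. It satisfies a Carleson embedding with tails (Lemma \ref{tails}). Its difference from the usual local approximation is a damped martingale, which is controlled by a second embedding.
\item In Section \ref{sec:hilbert}, which is independent of Section \ref{sec:general}, we treat the Hilbert transform. Here the same approximation is made with the Poisson kernel, and the proof reduces to Green's formula and the pointwise identity \eqref{identity}.
\item In Section \ref{sec:appl} we deduce Theorems \ref{main1} and \ref{main2}. We also treat commutators with several symbols, where the result appears to be new even without weights, and commutators with matrix symbols.
\end{enumerate}
Unlike \cite{LLO}, we deal only with $L^2$ and with smooth kernels; see Remark \ref{limits}.

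\subsection*{Notation}
The constants implicit in $\lesssim$ and $\eqsim$ may depend on $n$, $m$, the size $d$ of the matrices and the constants of the kernel. They never depend on weights, measures or symbols. Vectors are columns, and $e^*$ is the conjugate transpose of $e$. A \emph{form} is a non-negative Hermitian form, and we write $\omega(v)$ for $\omega(v,v)$.

\section{Preliminaries}\label{sec:prelim}
\subsection{Cubes}
All cubes and intervals are half-open, of the form $Q=a+[0,\ell(Q))^n$. We write $\mc D_j(Q)$ for the $2^{nj}$ dyadic subcubes of $Q$ of generation $j$, and set $\ch(Q):=\mc D_1(Q)$ and $\mc D(Q):=\bigcup_{j\ge0}\mc D_j(Q)$. The $k$-th ancestor of a dyadic cube $I$ is $I^{(k)}$, and $\hat I:=I^{(1)}$.

\subsection{Matrix measures}
Throughout, $\mathrm dV=V_0\dd\nu$ and $\mathrm dW=W_0\dd\nu$ are \emph{matrix measures} on $\R^n$. This means that $\nu$ is a positive Radon measure and $V_0,W_0\in L^1_{\loc}(\nu)$ take values in the positive semidefinite $d\times d$ matrices. The Hilbert space $L^2(V)$ consists of $\C^d$-valued functions, modulo those of norm zero, with
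$$\langle f,g\rangle_V:=\int g^*\dd V\,f.$$
Compactly supported continuous functions are dense in $L^2(V)$.

For a scalar kernel $L$ we consider
$$\Op(L)f(x):=\int L(x,y)\dd V(y)f(y)$$
as an operator from $L^2(V)$ to $L^2(W)$. Its adjoint has the same form, with kernel $\overline{L(y,x)}$ and with $V,W$ interchanged. Define the positive measure
$$\mathrm d\rho(x,y):=\tr\big(W_0(x)V_0(y)\big)\dd\nu(x)\dd\nu(y),$$
so that $\rho(E\times F)=\tr(W(E)V(F))$. Under the isometries $f\mapsto V_0^{1/2}f$ and $g\mapsto W_0^{1/2}g$, the operator $\Op(L)$ has kernel $L(x,y)W_0^{1/2}(x)V_0^{1/2}(y)$. Hence its Hilbert--Schmidt norm is
\begin{equation}\label{HS}
\|\Op(L)\|_{\rm HS}=\|L\|_{L^2(\rho)}.
\end{equation}
Set
$$\mc A:=\sup_Q\frac{\rho(Q\times Q)^{1/2}}{|Q|}.$$
By \eqref{HS}, for every cube $Q$,
\begin{equation}\label{block}
|L|\le|Q|^{-1}\chi_{Q\times Q}\quad\Longrightarrow\quad\|\Op(L)\|\le\mc A.
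\end{equation}
We say that $V$ and $W$ have \emph{no common point masses} if $W(\{x\})V(\{x\})=0$ for all $x$. Equivalently, $\rho$ vanishes on the diagonal. This holds whenever $\mc A<\infty$.

\begin{lemma}\label{local}
If $|L|\le\ell^{-n}$ and $L(x,y)=0$ for $|x-y|>\ell$, then $\|\Op(L)\|\lesssim\mc A$.
\end{lemma}

\begin{proof}
Tile $\R^n$ by cubes $Q$ of side $\ell$. Then $\Op(L)=\sum_Q\chi_{3Q}\Op(L)\chi_Q$. Apply \eqref{block} to each term and use the bounded overlap of the cubes $3Q$.
\end{proof}

\subsection{Singular integrals}\label{subs:sio}
A scalar kernel $K$ is \emph{smooth} if it is $C^{n+2}$ off the diagonal and
\begin{equation}\label{kernel}
|\partial_x^\alpha\partial_y^\beta K(x,y)|\le C_K|x-y|^{-n-|\alpha|-|\beta|},\qquad|\alpha|+|\beta|\le n+2.
\end{equation}
We also allow finite tuples $K=(K^1,\dots,K^l)$. All norms and testing constants are then maxima over the components. We call $K$ \emph{elliptic} if $\max_i|K^i(x,y)|\ge c|x-y|^{-n}$ for some $c>0$.

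Fix a smooth function $\eta\colon[0,\infty)\to[0,1]$ equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Set
$$\eta_\e(x,y):=\eta(|x-y|/\e),\qquad K_\e:=\eta_\e K,\qquad T_\e:=\Op(K_\e).$$
The kernels $K_\e$ satisfy \eqref{kernel} uniformly in $\e$, and $|K_\e|\lesssim\e^{-n}$. The operator $T_\e$ is defined on compactly supported $f\in L^2(V)$.

By a \emph{smooth singular integral} we mean an operator
$$Tf(x)=\lim_{\e\to0}\int K_\e(x,y)f(y)\dd y$$
with $K$ smooth, such that this limit and the one with $K(y,x)$ exist almost everywhere for all compactly supported $f\in L^1(\R^n)$. All homogeneous convolution kernels with smooth angular part of mean zero qualify.

\begin{definition}\label{constants}
Let $\mc P$ be the space of $\C^d$-valued polynomials of degree at most $n$. We set $\mc N:=\sup_\e\|T_\e\|_{L^2(V)\to L^2(W)}$ and let $\mf T$ be the best constant in
$$\|\chi_{3Q}T_\e(p\chi_Q)\|_W\le\mf T\,\|p\chi_Q\|_V$$
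for all $\e>0$, cubes $Q$ and $p\in\mc P$. The constant $\mf T_*$ is defined in the same way for the adjoint.
\end{definition}

The next lemma is a variant of the lower bound in \cite{IPT22}.

\begin{lemma}\label{necessity}
If $K$ is smooth and elliptic and $V,W$ have no common point masses, then $\mc A\lesssim\mc N$.
\end{lemma}

\begin{proof}
Let $\Lambda$ be a large constant, and let $Q,Q'$ be cubes of side $\ell$ at distance $D\ge\Lambda\ell$. For some component $K^i$ there is a number $\kappa$ with $|\kappa|\gtrsim D^{-n}$ and $|K^i-\kappa|\le C\Lambda^{-1}|\kappa|$ on $Q\times Q'$. The operator $\Op(\chi_{Q\times Q'})$ has rank at most $d$. So, by \eqref{HS}, for small $\e$,
$$\mc N\ge\|\chi_Q\Op(K^i_\e)\chi_{Q'}\|\ge\big(d^{-1/2}-C\Lambda^{-1}\big)|\kappa|\,\rho(Q\times Q')^{1/2}.$$
Fixing $\Lambda$ large enough, we obtain $\rho(Q\times Q')\lesssim\mc N^2D^{2n}$.

Now let $R$ be a cube. Off the diagonal, $R\times R$ is covered by products of cubes $Q,Q'\in\mc D_k(R)$, $k\ge1$, with $\Lambda\ell(Q)\le\dist(Q,Q')\lesssim\ell(Q)$. There are $O(2^{nk})$ such pairs for each $k$. Hence $\rho(R\times R)\lesssim\mc N^2|R|^2\sum_k2^{nk}2^{-2nk}$.
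\end{proof}

\section{An embedding principle on trees}\label{sec:embed}
In this section we isolate the idea used by Culiuc and Treil \cite{CT19} to prove the matrix Carleson embedding theorem. One first proves the embedding for penalized averages, where it follows by telescoping. The penalty is then removed by the following lemma, which is their argument.

\begin{lemma}\label{rational}
Let $X$ be a Hilbert space of dimension at most $D$, and let $\omega$ and $M$ be forms on $X$ with $M(v)\le\|v\|^2$. For $u\in X$ and $t\in[0,1]$, let $u^t$ be the minimizer of $v\mapsto\|u-v\|^2+tM(v)$. Then
$$\omega(u)\le C_D\int_0^1t\,\omega(u^t)\dd t.$$
\end{lemma}

\begin{proof}
Write $M(v)=\langle Bv,v\rangle$ with $0\le B\le1$, so that $u^t=(1+tB)^{-1}u$. Then $p(t):=\det(1+tB)\,u^t$ is a polynomial of degree less than $D$ with $p(0)=u$, and $1\le\det(1+tB)\le2^D$. Scalar polynomials $p$ of this degree satisfy $|p(0)|^2\le C_D\int_0^1t|p(t)|^2\dd t$. It remains to note that $\omega$ is a sum of squared moduli of linear functionals.
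\end{proof}

We need a version of the theorem of \cite{CT19} in which the vectors may be damped from one generation to the next. Consider a locally finite tree with root $o$, with parents and children denoted as for cubes. Suppose that each vertex $I$ carries a Hilbert space $X_I$ of dimension at most $D$ and a form $\omega_I$ on $X_I$. Suppose also that each $I\ne o$ carries a linear map $G_I\colon X_{\hat I}\to X_I$. We write $J\preceq I$ if $J$ is $I$ or a descendant of $I$. In that case $G_{J,I}\colon X_I\to X_J$ is the composition of the maps along the path from $I$ to $J$, with $G_{I,I}$ the identity.

\begin{prop}\label{tree}
Let $u_I\in X_I$ and $\delta_I\ge0$. Assume that for all $I$ and all $v\in X_I$,
\begin{enumerate}[\rm(i)]
\item $\sum_{I'\in\ch(I)}\|u_{I'}-G_{I'}v\|^2\le\|u_I-v\|^2+\delta_I^2$;
\item $\sum_{J\preceq I}\omega_J(G_{J,I}v)\le A\|v\|^2$.
\end{enumerate}
Then
$$\sum_I\omega_I(u_I)\le C_DA\Big(\|u_o\|^2+\sum_I\delta_I^2\Big).$$
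\end{prop}

\begin{proof}
We may assume that $A=1$. Let $M_I(v)$ be the sum in (ii). Then $M_I(v)=\omega_I(v)+\sum_{I'\in\ch(I)}M_{I'}(G_{I'}v)$. Fix $t\in[0,1]$ and let
$$\beta_I:=\min_{v\in X_I}\big(\|u_I-v\|^2+tM_I(v)\big),$$
with minimizer $u_I^t$. Using $G_{I'}u_I^t$ as a competitor for $\beta_{I'}$ and applying (i), we get
$$\sum_{I'\in\ch(I)}\beta_{I'}\le\beta_I+\delta_I^2-t\,\omega_I(u_I^t).$$
Since $\beta_I\ge0$ and $\beta_o\le\|u_o\|^2$, it follows that $t\sum_I\omega_I(u_I^t)\le\|u_o\|^2+\sum_I\delta_I^2$. Integrate in $t$ and apply Lemma \ref{rational}.
\end{proof}

\section{A testing theorem for smooth kernels}\label{sec:general}
The purpose of this section is to prove the following result, in the notation of Definition \ref{constants}.

\begin{theorem}\label{matrixT}
For every smooth kernel $K$ and all matrix measures $V,W$ on $\R^n$,
$$\mc N\lesssim\mc A+\mf T+\mf T_*.$$
If $K$ is elliptic and $V,W$ have no common point masses, the two sides are comparable.
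\end{theorem}

The last assertion follows from Lemma \ref{necessity}. Besides Section \ref{sec:embed}, the upper bound uses three known tools:
\begin{itemize}
\item the random good cubes of Nazarov, Treil and Volberg \cite{NTV03};
\item the piecewise polynomial wavelets of Alpert \cite{Alp93}, which Rahm, Sawyer and Wick \cite{RSW21} brought to two-weight problems together with polynomial testing;
\item the telescoping of Beylkin, Coifman and Rokhlin \cite{BCR91}.
\end{itemize}

We assume that $\mc A+\mf T+\mf T_*<\infty$ and that $K$ is scalar. Fix $0<\e<\e'$. In the rest of this section $K$ stands for $K_\e-K_{\e'}$, and $T:=\Op(K)$. This kernel satisfies \eqref{kernel} and the testing conditions with comparable constants, and $\|T\|<\infty$ by Lemma \ref{local}. It suffices to estimate $\|T\|$ uniformly, since $\langle Tf,g\rangle_W=\langle T_\e f,g\rangle_W$ for compactly supported $f,g$ and large $\e'$.

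\subsection{Reduction to a square function}
Fix a cube $Q_0$, set $\mc D:=\mc D(Q_0)$, and let $j(I)$ be the generation of $I\in\mc D$. We write
$$\|f\|_I:=\|f\chi_I\|_V,\qquad\langle f,g\rangle_I:=\langle f\chi_I,g\rangle_V.$$
Let $E_I$ be the orthogonal projection of $L^2(V)$ onto $X_I:=\{p\chi_I:p\in\mc P\}$. Set
$$E_j:=\sum_{I\in\mc D_j(Q_0)}E_I,\qquad\Delta_I:=\sum_{I'\in\ch(I)}E_{I'}-E_I.$$
The $\Delta_I$ are mutually orthogonal projections which annihilate $X_I$. If $f$ is supported in $Q_0$, then $E_jf\to f$. The corresponding operators on $L^2(W)$ carry the superscript $W$.

Let $\gamma:=\frac1{8(n+1)}$, and let $r\ge1$ be an integer, to be chosen depending only on $n$. A cube $J\in\mc D$ is \emph{good} if
\begin{equation}\label{good}
\dist(J,\R^n\setminus J^{(k)})\ge2^{-\gamma k}\ell(J^{(k)})\qquad\text{for all }r\le k<j(J),
\end{equation}
and \emph{bad} otherwise. For $I\in\mc D$ define the mutually orthogonal projections
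$$\Pi_I:=\sum_{J\in\mc D_r(I),\ J\text{ good}}\Delta_J^W.$$

If $\phi$ is supported in $I$ and agrees with an element of $\mc P$ on each $Q\in\mc D_{r+1}(I)$, then
\begin{equation}\label{piecewise}
\|\chi_IT\phi\|_W\lesssim_r(\mc A+\mf T)\|\phi\|_V.
\end{equation}
Indeed, $T(\phi\chi_Q)$ is controlled on $3Q$ by the testing condition and on $I\setminus3Q$ by \eqref{block}.

\begin{prop}\label{square}
For $s\in\{r,r+1\}$ and $f\in L^2(V)$ supported in $Q_0$,
$$\sum_{I\in\mc D}\|\Pi_ITE_{j(I)+s}f\|_W^2\lesssim_r(\mc A+\mf T)^2\|f\|_V^2.$$
\end{prop}

We first show that this estimate suffices.

\begin{proof}[Proof of Theorem \ref{matrixT}]
Let $f\in L^2(V)$ and $g\in L^2(W)$ be unit vectors supported in a cube $Q_*=a+[0,\ell_*)^n$. Choose $\xi\in[0,\ell_*)^n$ uniformly at random and set $Q_0:=a-\xi+[0,2\ell_*)^n\supset Q_*$. Let $f_{\rm bad}$ and $g_{\rm bad}$ be the sums of $\Delta_Jf$ and $\Delta_J^Wg$ over the bad cubes.

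Fix $j\ge1$ and condition on $\xi$ modulo $2^{1-j}\ell_*$. This determines the cubes $J$ of generation $j$ which meet $Q_*$, as well as $\Delta_Jf$ and $\Delta^W_Jg$. For $k<j$, the position of $J$ inside $J^{(k)}$ remains uniformly distributed. So $J$ is bad with probability $\lesssim\sum_{k\ge r}2^{-\gamma k}$, and the expectation of $\|f_{\rm bad}\|_V^2+\|g_{\rm bad}\|_W^2$ is $O(2^{-\gamma r})$. We fix $r=r(n)$, and then $\xi$, so that both norms are at most $\frac14$. With $f':=f-f_{\rm bad}$ and $g':=g-g_{\rm bad}$,
$$|\langle Tf,g\rangle_W|\le|\langle Tf',g'\rangle_W|+\tfrac12\|T\|.$$

By telescoping,
\begin{align*}
\langle Tf',g'\rangle_W=\langle TE_rf',E_r^Wg'\rangle_W&+\sum_{j\ge r}\big\langle TE_{j+1}f',(E_{j+1}^W-E_j^W)g'\big\rangle_W\\
&+\sum_{j\ge r}\big\langle(E_{j+1}-E_j)f',T^*E_j^Wg'\big\rangle_V.
\end{align*}
The first term is $O(\mc A+\mf T)$ by \eqref{piecewise}. The second equals
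$$\sum_{I\in\mc D}\langle\Pi_ITE_{j(I)+r+1}f',\Pi_Ig'\rangle_W,$$
which is $O(\mc A+\mf T)$ by Proposition \ref{square}. The third is $O(\mc A+\mf T_*)$ by the same proposition for $T^*$, with $s=r$. Taking the supremum over $f,g$ and absorbing $\frac12\|T\|$ finishes the proof.
\end{proof}

\subsection{Approximation with tails}
Set $\theta:=2^{-2n-1}$ and $X:=X_{Q_0}$. We regard each $e\in\C^d$ as a constant function in $X$. For $I\in\mc D$ define an inner product on $X$ by
$$\Theta_I(q,q'):=\sum_{k=0}^{j(I)}\theta^k\langle q,q'\rangle_{I^{(k)}}.$$
Thus $\Theta_I(q)=\|q\|_I^2+\theta\,\Theta_{\hat I}(q)$, where $\Theta_{\hat Q_0}:=0$.

Let $S\in\mc D$ and let $f\in L^2(V)$ be supported in $S$. Define functions on $X$ by
$$\Phi_{\hat S}(q):=\Theta_{\hat S}(q),\qquad\Phi_I(q):=\|f-q\|_I^2+\theta\,\Phi_{\hat I}(q),\quad I\in\mc D(S).$$
Let $q_I=q_I(f,S)$ be the minimizer of $\Phi_I$, and put $q_{\hat S}:=0$. The quadratic part of $\Phi_I$ is $\Theta_I$, so $\Phi_I(q)=\Phi_I(q_I)+\Theta_I(q-q_I)$. The same formula holds for $\hat S$. Consequently,
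\begin{equation}\label{recursion}
q_I\ \text{ minimizes }\ \|f-q\|_I^2+\theta\,\Theta_{\hat I}(q-q_{\hat I}).
\end{equation}
Set $\delta_I^2:=\Theta_I(q_I-q_{\hat I})$. The Euler equation for \eqref{recursion} and the inequality $\theta\,\Theta_{\hat I}\le\Theta_I$ give
\begin{equation}\label{euler}
|\langle f-q_I,q\rangle_I|=\theta\,|\Theta_{\hat I}(q_I-q_{\hat I},q)|\le\delta_I\,\Theta_I(q)^{1/2},\qquad q\in X.
\end{equation}

\begin{lemma}\label{tails}
We have $\sum_{I\in\mc D(S)}\delta_I^2\le\|f\|_V^2$. Moreover, let $\omega_I$, $I\in\mc D(S)$, be forms on $X$ such that
\begin{equation}\label{carleson}
\sum_{J\in\mc D(I)}\omega_J(q)\le A\sum_{k=0}^{j(I)}\theta^k2^{-k/4}\|q\|_{I^{(k)}}^2,\qquad I\in\mc D(S),\ q\in X.
\end{equation}
Then $\sum_{I\in\mc D(S)}\omega_I(q_I)\lesssim A\|f\|_V^2$.
\end{lemma}

\begin{proof}
We may assume that $A\sum_{k\ge0}2^{-k/4}=1$. Define
$$M_{\hat S}:=0,\qquad M_I:=\sum_{J\in\mc D(I)}\omega_J+\theta M_{\hat I},\quad I\in\mc D(S).$$
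Iterating this recursion and using \eqref{carleson}, we find $M_I\le\Theta_I$.

Fix $t\in[0,1]$. Let $\Phi_I^t:=\Phi_I+tM_I$, with minimum $\beta_I$ attained at $q_I^t$, and note that $\beta_{\hat S}=0$. We have
$$\Phi_I^t(q)-\theta\,\Phi_{\hat I}^t(q)=\|f-q\|_I^2+t\sum_{J\in\mc D(I)}\omega_J(q).$$
This shows that $c_I:=\beta_I-\theta\beta_{\hat I}\ge0$, and that
$$\sum_{I'\in\ch(I)}\big(\Phi_{I'}^t-\theta\,\Phi_I^t\big)+t\,\omega_I=\Phi_I^t-\theta\,\Phi_{\hat I}^t.$$
Evaluate this identity at $q_I^t$. Since $\Phi^t_{I'}(q)\ge\beta_{I'}+\Theta_{I'}(q-q_{I'}^t)$ and $\Phi_{\hat I}^t\ge\beta_{\hat I}$, we obtain
$$\sum_{I'\in\ch(I)}\big(c_{I'}+\Theta_{I'}(q_{I'}^t-q_I^t)\big)+t\,\omega_I(q_I^t)\le c_I.$$
Also $c_S+\Theta_S(q_S^t)\le\Phi_S^t(0)=\|f\|_V^2$. Summing over $I$, with $q^t_{\hat S}:=0$, yields
$$\sum_{I\in\mc D(S)}\big(\Theta_I(q_I^t-q_{\hat I}^t)+t\,\omega_I(q_I^t)\big)\le\|f\|_V^2.$$
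The case $t=0$ is the first claim. For the second, note that $q_I^t$ minimizes $\Theta_I(q-q_I)+tM_I(q)$. Integrate in $t$ and apply Lemma \ref{rational} in the space $(X,\Theta_I)$.
\end{proof}

\subsection{The distant part of the kernel}
Let $R\in\mc D$ and $\phi\in L^2(V)$. We denote by $\Omega_R(\phi)$ the best constant in
$$|\langle\psi\phi,e\rangle_R|\le\Omega_R(\phi)\,\Theta_R(e)^{1/2},$$
where $e\in\C^d$ and $\psi$ is a scalar function with $|\psi|+\ell(R)|\nabla\psi|\le1$ on each child of $R$. This is a seminorm, and $\Omega_R(\phi)\le\|\phi\|_R$. Every such $\psi$ is a uniformly convergent sum $\sum_{i\ge1}\sum_{Q\in\mc D_i(R)}c_Q\chi_Q$ with $|c_Q|\lesssim2^{-i}$. Therefore,
\begin{equation}\label{omega}
\Omega_R(\phi)\lesssim\sum_{i\ge1}2^{-i}\sup_{e\in\C^d:\ \Theta_R(e)\le1}\ \sum_{Q\in\mc D_i(R)}|\langle\phi,e\rangle_Q|.
\end{equation}

\begin{lemma}\label{far}
Let $I\in\mc D$, $1\le k\le j(I)$ and $\phi\in L^2(V)$. Then
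$$\|\Pi_IT(\phi\chi_{I^{(k)}\setminus I^{(k-1)}})\|_W\lesssim\mc A\,\theta^{k/2}2^{-k/4}\,\Omega_{I^{(k)}}(\phi).$$
\end{lemma}

\begin{proof}
Write $R:=I^{(k)}$ and $R':=I^{(k-1)}$. Let $J\in\mc D_r(I)$ be good. Then $R'=J^{(l)}$ with $l:=r+k-1\ge k$. Let $K_J(x,y)$ be $K(x,y)$ minus its Taylor polynomial in $x$ of degree $n$ at the center of $J$. For $x\in J$ and $y\in R\setminus R'$, \eqref{good} gives $|x-y|\gtrsim2^{-\gamma l}\ell(R)$. Hence, by \eqref{kernel},
$$|K_J(x,y)|+\ell(R)|\nabla_yK_J(x,y)|\lesssim\frac{2^{-l(n+1)}2^{\gamma l(2n+2)}}{|R|}\le\frac{\theta^{k/2}2^{-k/4}}{|R|}.$$

Since $\Delta_J^W$ annihilates $\mc P$, we have $\Delta_J^WT(\phi\chi_{R\setminus R'})=\Delta_J^W\zeta_J$, where
$$\zeta_J(x):=\chi_J(x)\int_{R\setminus R'}K_J(x,y)\dd V(y)\phi(y).$$
By the definition of $\Omega_R$, for all $e\in\C^d$,
$$|e^*\zeta_J(x)|^2\lesssim\frac{B^2}{|R|^2}\,\Theta_R(e),\qquad B:=\theta^{k/2}2^{-k/4}\,\Omega_R(\phi).$$
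Apply this to the columns $e$ of $W_0^{1/2}(x)$, add, integrate over $J$ and sum over $J$. We obtain
$$\sum_J\|\zeta_J\|_W^2\lesssim\frac{B^2}{|R|^2}\sum_{i=0}^{j(R)}\theta^i\rho(I\times R^{(i)})\le\mc A^2B^2\sum_{i\ge0}(4^n\theta)^i=2\mc A^2B^2.\qedhere$$
\end{proof}

Each cube is the $k$-th ancestor of $2^{nk}$ cubes, and $2^n\theta\le\frac14$. So Minkowski's inequality gives, for $S\in\mc D$ and any numbers $a_R\ge0$,
\begin{equation}\label{ancestors}
\sum_{I\in\mc D(S)}\Big(\sum_{k\ge0:\ I^{(k)}\subseteq S}\theta^{k/2}a_{I^{(k)}}\Big)^2\le4\sum_{R\in\mc D(S)}a_R^2.
\end{equation}

\begin{lemma}\label{twoterms}
Let $S\in\mc D$, let $f\in L^2(V)$ be supported in $S$, and let $q_I=q_I(f,S)$. Then
\begin{align}
\sum_{I\in\mc D(S)}\|\Pi_IT(q_I\chi_S)\|_W^2&\lesssim(\mc A+\mf T)^2\|f\|_V^2,\label{para}\\
\sum_{I\in\mc D(S)}\big\|\Pi_IT\big((f-q_I)\chi_{S\setminus I}\big)\big\|_W^2&\lesssim\mc A^2\|f\|_V^2.\label{outside}
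\end{align}
\end{lemma}

\begin{proof}
All sums over $k$ below are restricted to $I^{(k)}\subseteq S$.

Set $\omega_J(q):=\|\Pi_JT(q\chi_S)\|_W^2$. Given $I\in\mc D(S)$, split $S$ into $I$ and the sets $I^{(k)}\setminus I^{(k-1)}$, $k\ge1$. On $I$ we use the testing condition. On the other sets we use Lemma \ref{far} for each $J\in\mc D_i(I)$, noting that $I^{(k)}=J^{(k+i)}$. This gives
\begin{align*}
\Big(\sum_{J\in\mc D(I)}\omega_J(q)\Big)^{1/2}&\lesssim\mf T\|q\|_I+\mc A\sum_{k\ge1}2^{-k/4}\Big(\sum_{i\ge0}2^{ni}\theta^{k+i}\Big)^{1/2}\|q\|_{I^{(k)}}\\
&\lesssim(\mc A+\mf T)\Big(\sum_{k\ge0}\theta^k2^{-k/4}\|q\|_{I^{(k)}}^2\Big)^{1/2}.
\end{align*}
So \eqref{para} follows from Lemma \ref{tails}.

We turn to \eqref{outside}. Set $a_R:=\Omega_R(f-q_R)$ for $R\in\mc D(S)$. We claim that
\begin{equation}\label{bessel}
\sum_{R\in\mc D(S)}a_R^2\lesssim\|f\|_V^2.
\end{equation}
Let $\Theta_R(e)\le1$. The recursion for $\Theta$ and induction on $i$ show that $\sum_{Q\in\mc D_i(R)}\Theta_Q(e)\le2$. For $Q\in\mc D_i(R)$ we have, by \eqref{euler},
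$$|\langle f-q_R,e\rangle_Q|\le\delta_Q\,\Theta_Q(e)^{1/2}+\sum_{J\in\mc D:\ Q\subseteq J\subsetneq R}\|q_J-q_{\hat J}\|_Q\,\|e\|_Q.$$
Since $\|q_J-q_{\hat J}\|_J\le\delta_J$, the Cauchy--Schwarz inequality yields
$$\sum_{Q\in\mc D_i(R)}|\langle f-q_R,e\rangle_Q|\lesssim\sum_{l=1}^i\Big(\sum_{J\in\mc D_l(R)}\delta_J^2\Big)^{1/2}.$$
Hence, by \eqref{omega}, $a_R^2\lesssim\sum_{l\ge1}2^{-l}\sum_{J\in\mc D_l(R)}\delta_J^2$. Now \eqref{bessel} follows from Lemma \ref{tails}.

Next, since $\Theta_{I^{(i)}}(q)\ge\theta^{k-i}\|q\|_{I^{(k)}}^2$ for $i\le k$, we have
$$\Omega_{I^{(k)}}(f-q_I)\le a_{I^{(k)}}+\|q_I-q_{I^{(k)}}\|_{I^{(k)}}\le a_{I^{(k)}}+\sum_{i=0}^{k-1}\theta^{(i-k)/2}\delta_{I^{(i)}}.$$
Insert this into Lemma \ref{far} and sum over $k$. We obtain
$$\big\|\Pi_IT\big((f-q_I)\chi_{S\setminus I}\big)\big\|_W\lesssim\mc A\sum_{k\ge0}\theta^{k/2}\big(a_{I^{(k)}}+\delta_{I^{(k)}}\big).$$
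Together with \eqref{ancestors}, \eqref{bessel} and Lemma \ref{tails}, this proves \eqref{outside}.
\end{proof}

\subsection{The local part}
It remains to compare $q_I$ with the local approximation $E_If$. The sum of $\|E_If-q_I\|_I^2$ is not controlled by $\|f\|_V^2$ in general, so \eqref{piecewise} does not suffice here.

\begin{lemma}\label{damped}
Let $f\in L^2(V)$ be supported in $Q_0$, and let $q_I=q_I(f,Q_0)$. Then
$$\sum_{I\in\mc D}\|\Pi_IT(E_If-q_I\chi_I)\|_W^2\lesssim(\mc A+\mf T)^2\|f\|_V^2.$$
\end{lemma}

\begin{proof}
For $v\in X_I$, let $q\in X$ minimize $\|v-q\|_I^2+\theta\,\Theta_{\hat I}(q)$, and set $\Gamma_Iv:=v-q\chi_I$. This defines a linear map on $X_I$. Comparison with $q=0$ shows that it is a contraction.

Let $S\in\mc D$ and let $h\in L^2(V)$ be supported in $S$. For $I\in\mc D(S)$ put
$$u_I(h,S):=E_Ih-q_{\hat I}(h,S)\chi_I\in X_I.$$
By \eqref{recursion} and the identity $\|h-q\|_I^2=\|h-E_Ih\|_I^2+\|E_Ih-q\|_I^2$, we have
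\begin{equation}\label{gamma}
\Gamma_Iu_I(h,S)=E_Ih-q_I(h,S)\chi_I.
\end{equation}
Therefore, for $I'\in\ch(I)$,
\begin{equation}\label{evolution}
u_{I'}(h,S)=\big(\Gamma_Iu_I(h,S)+\Delta_Ih\big)\chi_{I'}.
\end{equation}

We apply Proposition \ref{tree} on the tree $\mc D$, with
$$u_I:=u_I(f,Q_0),\qquad G_{I'}v:=(\Gamma_Iv)\chi_{I'},\qquad\omega_I(v):=\|\Pi_IT\Gamma_Iv\|_W^2.$$
Since $\Delta_If\perp X_I$, \eqref{evolution} gives
$$\sum_{I'\in\ch(I)}\|u_{I'}-G_{I'}v\|_V^2=\|\Gamma_I(u_I-v)\|_V^2+\|\Delta_If\|_V^2.$$
So condition (i) holds with the numbers $\|\Delta_If\|_V$.

To verify (ii), take $S\in\mc D$ and $v\in X_S$. Then $u_S(v,S)=v$, and $\Delta_Iv=0$ for $I\in\mc D(S)$. Hence $G_{I,S}v=u_I(v,S)$ by \eqref{evolution}. Writing $q_I':=q_I(v,S)$, we get from \eqref{gamma} that
$$\Gamma_IG_{I,S}v=(v-q_I')\chi_I=v-q_I'\chi_S-(v-q_I')\chi_{S\setminus I}.$$
We apply the testing condition to the first term on the right, and Lemma \ref{twoterms}, with $v$ in place of $f$, to the other two. This gives
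$$\sum_{I\in\mc D(S)}\omega_I(G_{I,S}v)\lesssim(\mc A+\mf T)^2\|v\|_V^2.$$
Finally, $\|u_{Q_0}\|_V^2+\sum_I\|\Delta_If\|_V^2=\|f\|_V^2$. The lemma follows from Proposition \ref{tree} and \eqref{gamma}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{square}]
With $q_I=q_I(f,Q_0)$ and $N=j(I)+s$, write
\begin{align*}
E_Nf&=(E_Nf-E_If)\chi_I+(E_If-q_I\chi_I)+q_I\chi_{Q_0}\\
&\qquad+(f-q_I)\chi_{Q_0\setminus I}-(f-E_Nf)\chi_{Q_0\setminus I}.
\end{align*}
The first term is handled by \eqref{piecewise}, since $\sum_I\|E_{j(I)+s}f-E_If\|_I^2\le s\|f\|_V^2$. The next three are handled by Lemmas \ref{damped} and \ref{twoterms}.

For the last term, let $R$ be an ancestor of $I$. For $Q\in\mc D_i(R)$ we have $\langle\phi,e\rangle_Q=\langle E_{j(R)+i}\phi,e\rangle_Q$. Since $N\ge j(R)$, \eqref{omega} gives
$$\Omega_R(f-E_Nf)\lesssim a_R:=\sum_{i\ge1}2^{-i}\|(E_{j(R)+i}-E_{j(R)})f\|_R.$$
Moreover, $\sum_Ra_R^2\le\sum_{i\ge1}2^{-i}i\,\|f\|_V^2$. Lemma \ref{far} and \eqref{ancestors} complete the proof.
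\end{proof}

\section{The Hilbert transform with matrix measures}\label{sec:hilbert}
In this section $n=1$ and $K(x,y)=1/(x-y)$, and we write $H_\e$ for $T_\e$. For $z=u+is$ with $s>0$, set
$$k_z(x):=\frac{\sqrt s}{x-z},\qquad P_z(x):=|k_z(x)|^2,\qquad\wt P_z(x):=\frac{u-x}{|x-z|^2}.$$
Define
$$\mc A_P:=\sup_z\Big(\iint P_z(x)P_z(y)\dd\rho(x,y)\Big)^{1/2},$$
and note that $\mc A\le\mc A_P$. Let $\mf H$ be the best constant in
$$\|\chi_IH_\e(e\chi_I)\|_W\le\mf H\,\|e\chi_I\|_V$$
for all $\e>0$, intervals $I$ and constant vectors $e\in\C^d$. Let $\mf H_*$ be the same constant with $V$ and $W$ interchanged.

\begin{theorem}\label{matrixH}
If the matrix measures $V,W$ on $\R$ have no common point masses, then
$$\mc N\eqsim\mc A_P+\mf H+\mf H_*,$$
with constants depending only on $d$.
\end{theorem}

The following points relate this to earlier work.
\begin{itemize}
\item For $d=1$ this is the theorem of \cite{La14,LSSU14}. We do not use it.
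\item Our proof goes through testing on the functions $k_z$. Reproducing kernel tests for the two-weight Hilbert transform were studied by Nazarov and Volberg \cite{NV02}.
\item Green's formula for harmonic extensions of matrix weights was used in the one-weight problem by Treil and Volberg \cite{TV97}.
\end{itemize}

Restricting $V$ and $W$ to an interval increases none of the four constants. Moreover, $\mc N$ and $\mc A_P$ are the suprema of their values over such restrictions. We may therefore assume that $V$ and $W$ are compactly supported.

For a vector- or matrix-valued measure $\alpha$ we write $\alpha(z):=\int P_z\dd\alpha$ and $\wt\alpha(z):=\int\wt P_z\dd\alpha$. In this notation,
$$\mc A_P=\sup_z\|W(z)^{1/2}V(z)^{1/2}\|_{\rm HS},\qquad\|k_ze\|_V=|V(z)^{1/2}e|.$$
Let $\mf K$ be the best constant in $\|H_\e(k_ze)\|_W\le\mf K\|k_ze\|_V$ for all $\e$, $z$ and $e$, and let $\mf K_*$ be its dual. We will use the elementary identities
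\begin{align}
\frac{k_z(y)-k_z(x)}{x-y}&=\frac{k_z(x)}{y-z}=\frac{k_z(y)}{x-z},\label{kcomm}\\
\frac{P_z(x)-P_z(y)}{x-y}&=P_z(x)\wt P_z(y)+\wt P_z(x)P_z(y).\label{Pcomm}
\end{align}

The upper bound in Theorem \ref{matrixH} is the combination of two statements.

\begin{prop}\label{green}
We have $\mc N\lesssim\mc A_P+\mf K+\mf K_*$.
\end{prop}

\begin{prop}\label{intervals}
We have $\mf K\lesssim\mc A_P+\mf H$ and $\mf K_*\lesssim\mc A_P+\mf H_*$.
\end{prop}

\subsection{Green's formula}
We sum over repeated indices $j\in\{1,2\}$, where $(\partial_1,\partial_2):=(\partial_u,\partial_s)$ and $(\partial_1^\perp,\partial_2^\perp):=(-\partial_s,\partial_u)$. Since $P_z(x)+i\wt P_z(x)=i/(z-x)$, the functions $\alpha(z)$ and $\wt\alpha(z)$ are harmonic, and $\partial_j\wt\alpha=\partial_j^\perp\alpha$.

Given $f\in L^2(V)$, let $\mathrm dF:=\mathrm dV\,f$. The range of $V(z)$ equals the range $Y$ of $V(\R)$ for every $z$, and it contains $F(z)$. So there is a unique smooth $Y$-valued function $\bbf$ with
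$$F(z)=V(z)\bbf(z).$$
The vector $\bbf(z)$ minimizes $e\mapsto\|k_z(f-e)\|_V^2$, and the minimum is
$$\beta_f(z):=\|k_zf\|_V^2-\bbf^*V\bbf.$$
Here and below, $V$ and $W$ in pointwise formulas mean $V(z)$ and $W(z)$. Since $V$ and $V\bbf$ are harmonic,
\begin{equation}\label{laplace}
\tfrac12V\Delta\bbf=-\partial_jV\,\partial_j\bbf,\qquad-\tfrac12\Delta\beta_f=\partial_j\bbf^*\,V\,\partial_j\bbf=:|\nabla\bbf|_V^2.
\end{equation}
The same notation applies to $g\in L^2(W)$, with $G=W\bbg$.

Every function $\phi$ to which we apply Green's formula is smooth in the upper half-plane. Near infinity it equals $s|z|^{-2}$ times a smooth function of $1/z$, because $P_z(x)=s|z|^{-2}|1-x/z|^{-2}$. Hence $\phi^\flat(s):=\int\phi(u+is)\dd u$ satisfies $(\phi^\flat)''=\int\Delta\phi\dd u$. This has two consequences.
\begin{enumerate}[(G1)]
\item If $\Delta\phi\le0$ and $0\le\phi^\flat\le C$, then $\iint|\Delta\phi|\,s\dd u\dd s\le C$.
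\item If $\phi^\flat$ is bounded on $[1,\infty)$, then $|\phi^\flat(s_1)-\phi^\flat(s_2)|\le\iint|\Delta\phi|\,s\dd u\dd s$ for all $s_1,s_2>0$.
\end{enumerate}
Indeed, in (G2) we may assume that the integral is finite. In both cases $(\phi^\flat)'$ then has a limit at infinity, which must be zero, and it remains to integrate twice.

Since $\int P_{u+is}(x)\dd u=\pi$, (G1) and \eqref{laplace} give
\begin{equation}\label{energy}
\int\bbf^*V\bbf\dd u\le\pi\|f\|_V^2,\qquad\iint|\nabla\bbf|_V^2\,s\dd u\dd s\le\frac\pi2\|f\|_V^2.
\end{equation}

\begin{proof}[Proof of Proposition \ref{green}]
Multiplying $W$ by a constant, we may assume that $\mc A_P+\mf K+\mf K_*\le1$.

\emph{Step 1: the Hilbert transforms of the measures.} Consider the matrix function $h_\e(x):=\int K_\e(x,y)\dd V(y)$. By \eqref{kcomm},
$$H_\e(k_ze)=k_zh_\e e+k_z\Op\Big(\frac{\eta_\e(x,y)}{y-z}\Big)e.$$
The measure $\rho$ is finite and vanishes on the diagonal. So, by \eqref{HS}, the last term tends to $k_z(iV(z)-\wt V(z))e$ in $L^2(W)$ as $\e\to0$. In particular, the columns of $h_\e$ stay bounded in $L^2(W)$. Let $h_1$ be a weak limit of $h_\e$ along a sequence $\e\to0$. Since $\|k_zV(z)e\|_W\le\mc A_P|V(z)^{1/2}e|$, we obtain
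\begin{equation}\label{garsia}
\|k_z(h_1-\wt V(z))e\|_W\le|V(z)^{1/2}e|\qquad\text{for all }z,e.
\end{equation}
Interchanging $V$ and $W$ and passing to a subsequence, we obtain in the same way a matrix function $h_2$ with columns in $L^2(V)$.

Define $\bbh_1$ and $\bbh_2$ column by column, so that $W\bbh_1=\int P_z\dd W\,h_1$ and $V\bbh_2=\int P_z\dd V\,h_2$. By the antisymmetry of $K_\e$ and \eqref{Pcomm},
$$W\bbh_1+\bbh_2^*V=\lim_\e\iint K_\e(x,y)\big(P_z(x)-P_z(y)\big)\dd W(x)\dd V(y)=W\wt V+\wt WV.$$
We may thus define
\begin{equation}\label{tau}
\tau:=W(\bbh_1-\wt V)=(\wt W-\bbh_2^*)V.
\end{equation}
Since $\tau(z)=\int P_z\dd W\,(h_1-\wt V(z))$, \eqref{garsia} implies that
\begin{equation}\label{taubound}
|e_2^*\,\tau\,e_1|\le|V^{1/2}e_1|\,|W^{1/2}e_2|,\qquad e_1,e_2\in\C^d.
\end{equation}

\emph{Step 2: an embedding.} Set $\omega_z(e):=|\nabla(\bbh_1e)|_W^2(z)$ for constant $e$. We claim that
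\begin{equation}\label{contembed}
\iint\omega_z(\bbf(z))\,s\dd u\dd s\lesssim\|f\|_V^2.
\end{equation}
Let $M_z(e):=\min_{e'\in\C^d}\|k_z(h_1e-e')\|_W^2$. By \eqref{garsia}, $M_z(e)\le e^*V(z)e$, and by \eqref{laplace}, $\Delta_zM_z(e)=-2\omega_z(e)$. For $t\in[0,1]$ put
$$\beta^t(z):=\min_{e\in Y}\big(\|k_z(f-e)\|_V^2+tM_z(e)\big),$$
with minimizer $\bbf^t(z)$. Freezing $e=\bbf^t(z_0)$ in the bracket gives a function of $z$ which majorizes $\beta^t$ and agrees with it at $z_0$. Hence $\Delta\beta^t\le-2t\,\omega_z(\bbf^t)$. Since $0\le\beta^t\le\|k_zf\|_V^2$, (G1) yields
$$2t\iint\omega_z(\bbf^t)\,s\dd u\dd s\le\pi\|f\|_V^2.$$
Now \eqref{contembed} follows from Lemma \ref{rational}, applied in $Y$ with the norm $|V(z)^{1/2}e|$.

\emph{Step 3: the main identity.} Let $f\in L^2(V)$ and $g\in L^2(W)$ be unit vectors, and set $\phi:=G^*\wt F+\bbg^*\tau\bbf$. We claim that
\begin{equation}\label{identity}
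\begin{aligned}
\tfrac12\Delta\phi&=\partial_j\bbg^*\,\tau\,\partial_j\bbf+\partial_j\bbg^*\,WV\,\partial_j^\perp\bbf\\
&\qquad+\partial_j\bbg^*\,W(\partial_j\bbh_1)\bbf-\bbg^*(\partial_j\bbh_2^*)V\,\partial_j\bbf.
\end{aligned}
\end{equation}
By \eqref{laplace} and the two expressions for $\tau$ in \eqref{tau},
\begin{align*}
\tfrac12(\Delta\bbg^*)\tau+\partial_j\bbg^*\,\partial_j\tau&=\partial_j\bbg^*\,W(\partial_j\bbh_1-\partial_j\wt V),\\
\tfrac12\tau\Delta\bbf+\partial_j\tau\,\partial_j\bbf&=(\partial_j\wt W-\partial_j\bbh_2^*)V\,\partial_j\bbf.
\end{align*}
Also $\frac12\Delta\tau=-\partial_jW\,\partial_j\wt V$, because $W\bbh_1$ is harmonic. Therefore,
\begin{align*}
\tfrac12\Delta(\bbg^*\tau\bbf)&=\partial_j\bbg^*\,\tau\,\partial_j\bbf-\bbg^*(\partial_jW)(\partial_j\wt V)\bbf\\
&\qquad+\partial_j\bbg^*\,W(\partial_j\bbh_1-\partial_j\wt V)\bbf+\bbg^*(\partial_j\wt W-\partial_j\bbh_2^*)V\,\partial_j\bbf.
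\end{align*}
On the other hand, using $(\partial_jW)V\partial_j^\perp\bbf=-(\partial_j\wt W)V\partial_j\bbf$, we have
\begin{align*}
\tfrac12\Delta(G^*\wt F)&=\partial_j(\bbg^*W)\,\partial_j^\perp(V\bbf)\\
&=\partial_j\bbg^*\,WV\,\partial_j^\perp\bbf+\bbg^*(\partial_jW)(\partial_j\wt V)\bbf\\
&\qquad+\partial_j\bbg^*\,W(\partial_j\wt V)\bbf-\bbg^*(\partial_j\wt W)V\,\partial_j\bbf.
\end{align*}
When the two expressions are added, all terms with derivatives of $\wt V$ or $\wt W$ cancel. This proves \eqref{identity}.

\emph{Step 4: conclusion.} By \eqref{taubound} and $\mc A_P\le1$, each of the first two terms in \eqref{identity} is at most $|\nabla\bbf|_V|\nabla\bbg|_W$ in modulus. The third is at most $\omega_z(\bbf)^{1/2}|\nabla\bbg|_W$, and the fourth is symmetric to it. By \eqref{energy}, \eqref{contembed} and their versions with $V$ and $W$ interchanged,
$$\iint|\Delta\phi|\,s\dd u\dd s\lesssim1.$$
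Next, $\int|\bbg^*\tau\bbf|\dd u\le\pi$ by \eqref{taubound} and \eqref{energy}. The semigroup property gives
$$\int G^*\wt F\dd u=\pi\langle\Op(L_{2s})f,g\rangle_W,\qquad L_\e(x,y):=\frac{x-y}{(x-y)^2+\e^2},$$
and this tends to zero as $s\to\infty$. So (G2) shows that $\|\Op(L_\e)\|\lesssim1$ for all $\e>0$. Finally, $|K_\e-L_\e|\lesssim\e^2(\e+|x-y|)^{-3}$. Applying Lemma \ref{local} with $\ell=2^k\e$ and summing over $k\ge0$, we get $\|H_\e-\Op(L_\e)\|\lesssim\mc A\le1$.
\end{proof}

\subsection{Testing on intervals}
To prove Proposition \ref{intervals} we need a matrix form of Hardy's inequality. Given $c\in\R$ and $\e>0$, set for $j\ge0$
$$r_j:=2^j\e,\qquad B_j:=[c-r_j,c+r_j),\qquad A_0:=B_0,\qquad A_{j+1}:=B_{j+1}\setminus B_j.$$

\begin{lemma}\label{hardy}
We have
$$\Big\|\sum_{|j-k|\ge2}\chi_{A_j}H_\e\chi_{A_k}\Big\|\lesssim\mc A_P.$$
Moreover, $\|\chi_IH_\e\chi_J\|\lesssim\mc A_P$ for any two disjoint intervals $I,J$.
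\end{lemma}

\begin{proof}
By duality it suffices to consider $k\le j-2$. For $x\in A_j$ and $y\in A_k$ we have $|K_\e(x,y)-K_\e(x,c)|\lesssim2^{k-j}/r_j$. By \eqref{block} and Schur's test, these differences contribute an operator of norm $O(\mc A)$. Since $|K_\e(x,c)|\lesssim1/r_j$, it remains to show that
\begin{equation}\label{hardyineq}
\sum_{j\ge0}\omega_j(u_j)\lesssim\mc A_P^2\|f\|_V^2,
\end{equation}
where $u_j:=\int_{B_j}\mathrm dV\,f$ and $\omega_j(e):=r_j^{-2}e^*W(A_{j+2})e$.

Let $X_j\subseteq\C^d$ be the image of $L^2(V)$ under $\phi\mapsto\int_{B_j}\mathrm dV\,\phi$, with the quotient norm. We apply Proposition \ref{tree} to the chain $X_0\subseteq X_1\subseteq\cdots$, with the inclusions as maps. Condition (i) holds with $\delta_j=\|f\chi_{A_{j+1}}\|_V$. For (ii), let $z_j:=c+ir_j$. Then
$$\sum_{l\ge j}r_l^{-2}W(A_{l+2})\lesssim r_j^{-1}W(z_j),\qquad V(B_j)\le2r_jV(z_j).$$
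Hence, for $e=\int_{B_j}\mathrm dV\,\phi$,
$$\sum_{l\ge j}\omega_l(e)\lesssim r_j^{-1}\|W(z_j)^{1/2}V(B_j)^{1/2}\|^2\|\phi\|_V^2\lesssim\mc A_P^2\|\phi\|_V^2.$$
This proves \eqref{hardyineq}.

For the second claim, choose $c$ so that $I$ and $J$ lie on opposite sides of $c$. Then $|K_\e|\lesssim1/r_j$ on $(I\cap A_j)\times J$. So the remaining blocks, with $|j-k|\le1$, are controlled by \eqref{block}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{intervals}]
Apply Lemma \ref{hardy} with $c=\operatorname{Re}z$. Split each $A_j$ with $j\ge1$ into its two intervals. Among the blocks with $|j-k|\le1$, each interval interacts with boundedly many others. Pairs of distinct intervals are covered by the second part of Lemma \ref{hardy}, and the pair $(A_0,A_0)$ is covered by \eqref{block}.

It remains to estimate $\chi_IH_\e(k_ze\chi_I)$ for an interval $I$ of $A_j$ with $j\ge1$. On $I$ we have $|x-z|\ge|I|$, and $|k_z|$ varies by a factor of at most $2$. By \eqref{kcomm},
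$$H_\e(k_ze\chi_I)=k_zH_\e(e\chi_I)+\Op\Big(\frac{\eta_\e(x,y)}{x-z}\Big)(k_ze\chi_I).$$
So the testing condition and \eqref{block} give
$$\|\chi_IH_\e(k_ze\chi_I)\|_W\lesssim(\mf H+\mc A)\|k_ze\chi_I\|_V.$$
Summing the squares proves the bound for $\mf K$. The bound for $\mf K_*$ is symmetric.
\end{proof}

\begin{proof}[Proof of Theorem \ref{matrixH}]
Only $\mc A_P\lesssim\mc N$ is left, and for this we use a standard Blaschke factor argument. Let $\vartheta(x):=(x-z)/(x-\bar z)$. The operator $H_\e-\vartheta H_\e\bar\vartheta$ has norm at most $2\mc N$ and kernel
$$-2i\,\eta_\e(x,y)\,\overline{k_z(x)}\,k_z(y).$$
By \eqref{HS}, it converges as $\e\to0$ to an operator of rank at most $d$ with Hilbert--Schmidt norm $2(\iint P_z(x)P_z(y)\dd\rho)^{1/2}$. Hence $\mc A_P\le\sqrt d\,\mc N$.
\end{proof}

\section{Two-weight bounds for commutators}\label{sec:appl}
We now return to principal value operators and weights. Let $v\colon\R^n\to\C^{d\times d_1}$ and $w\colon\R^n\to\C^{d\times d_2}$ be locally square integrable. Let $T$ be a smooth singular integral, and let $T^*$ have kernel $\overline{K(y,x)}$. For compactly supported $f\in L^2(\R^n;\C^{d_1})$ and $g\in L^2(\R^n;\C^{d_2})$, set
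$$Uf:=w^*T(vf),\qquad U'g:=v^*T^*(wg).$$
We let $\mc A$ and $\mc A_P$ refer to the measure $\mathrm d\rho=\|w(x)^*v(y)\|_{\rm HS}^2\dd x\dd y$.

\begin{theorem}\label{general}
The following estimates hold for the unweighted $L^2$ norm of $U$.
\begin{enumerate}[\rm(i)]
\item Let $\mf C$ be the best constant such that, for all cubes $Q$ and all $p\in\mc P$,
$$\|\chi_{3Q}U(v^*p\chi_Q)\|_2\le\mf C\|v^*p\chi_Q\|_2,\qquad\|\chi_{3Q}U'(w^*p\chi_Q)\|_2\le\mf C\|w^*p\chi_Q\|_2.$$
Then $\|U\|\lesssim\mc A+\mf C$. If $T$ is elliptic, then $\|U\|\eqsim\mc A+\mf C$.
\item Let $T=H$, and define $\mf C_0$ as in {\rm(i)}, but with constant $p$ and with $\chi_Q$ in place of $\chi_{3Q}$. Then $\|U\|\eqsim\mc A_P+\mf C_0$.
\end{enumerate}
\end{theorem}

\begin{proof}
Set $\mathrm dV:=vv^*\mathrm dx$, $\mathrm dW:=ww^*\mathrm dx$ and $T_0f:=T(vv^*f)$. The map $f\mapsto v^*f$ is an isometry of $L^2(V)$ onto the space of $L^2$ functions which lie pointwise in the range of $v^*$. Multiplication by $v$ annihilates the orthogonal complement of this space. The same holds for $w$. Hence $\|U\|=\|T_0\|_{L^2(V)\to L^2(W)}$. Moreover, $\mf C$ and $\mf C_0$ are the testing constants of Sections \ref{sec:general} and \ref{sec:hilbert}, with $T_0$ in place of $T_\e$. By Fatou's lemma, $\|T_0\|\le\mc N$.

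We check that the testing conditions pass from $T_0$ to $T_\e$. If $\ell(Q)\le4\e$, then $\|\chi_{3Q}T_\e\chi_Q\|\lesssim\mc A$ by \eqref{block}. Otherwise, divide $Q$ into congruent cubes $Q_i$ with $2\e<\ell(Q_i)\le4\e$. The function $(T_0-T_\e)(p\chi_{Q_i})$ is supported in $3Q_i$. By the previous case its norm is $\lesssim(\mf C+\mc A)\|p\chi_{Q_i}\|_V$. The cubes $3Q_i$ have bounded overlap, so $\mf T\lesssim\mf C+\mc A$, and likewise for $\mf T_*$. The upper bound in (i) now follows from Theorem \ref{matrixT}.

In case (ii), Lemma \ref{hardy} for the measures restricted to $3I$, together with Fatou's lemma, gives
$$\|\chi_{3I}T_0(e\chi_I)\|_W\lesssim(\mf C_0+\mc A_P)\|e\chi_I\|_V.$$
The argument just given then yields $\mf H+\mf H_*\lesssim\mf C_0+\mc A_P$, and Theorem \ref{matrixH} applies.

For the lower bounds, the proofs of $\mc A\lesssim\mc N$ and $\mc A_P\lesssim\mc N$ apply unchanged with $T_0$ in place of $T_\e$. The testing constant of $U$ is at most $\|U\|$. Finally, the transfer just described shows that $\|T_\e\|\lesssim\|T_0\|+\mc A$, since it works for any function in place of $p$. Taking adjoints and using Fatou's lemma, we get $\|U'\|\lesssim\|U\|+\mc A$. This bounds the dual testing constant.
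\end{proof}

\begin{proof}[Proof of Theorems \ref{main1} and \ref{main2}]
Apply Theorem \ref{general} with $d=m+1$, $d_1=d_2=1$ and
$$v:=\sigma^{1/2}\big(b^k\big)_{k=0}^m,\qquad w:=\lambda^{1/2}\Big((-1)^k\binom mk\bar b^{\,m-k}\Big)_{k=0}^m.$$
Then $w(x)^*v(y)=\lambda(x)^{1/2}(b(x)-b(y))^m\sigma(y)^{1/2}$. Thus $\mc A$ and $\mc A_P$ are the constants of the introduction, and $Uf=\lambda^{1/2}T_b^m(\sigma^{1/2}f)$. In particular, $\|U\|=\|T_b^m\|_{L^2(\mu)\to L^2(\lambda)}$. Further,
$$\overline{U'g}=(-1)^m\sigma^{1/2}(T^t)_b^m(\lambda^{1/2}\bar g).$$
As $p$ runs over $\mc P$, the functions $v^*p$ and $\overline{w^*p}$ are exactly the functions $\sigma^{1/2}\varphi$ and $\lambda^{1/2}\varphi$ with $\varphi$ as in \eqref{testb}. Constant $p$ correspond to $\varphi\in\operatorname{span}\{1,\bar b,\dots,\bar b^m\}$, and $H^t=-H$.
\end{proof}

\subsection{Other commutators}
Theorem \ref{general} also applies to two questions for which the known necessary and sufficient conditions differ by a bump. In both examples $T$ is smooth and elliptic.

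\begin{example}
The commutator $[b_m,[\dots,[b_1,T]]]$ has kernel
$$K(x,y)\prod_{i=1}^m\big(b_i(x)-b_i(y)\big).$$
Its unweighted $L^2$ boundedness under joint conditions on the symbols was studied for $m=2$ by Hyt\"onen, Li and Oikari \cite{HLO20}. Suppose that $b_E:=\prod_{i\in E}b_i\in L^2_{\loc}$ for all $E\subseteq\{1,\dots,m\}$. Take $v=(b_E)_E$ and $w=((-1)^{|E|}\overline{b_{E^c}})_E$. By Theorem \ref{general}, the commutator is bounded on $L^2(\R^n)$ if and only if
$$\sup_Q\frac1{|Q|^2}\int_Q\int_Q\prod_{i=1}^m|b_i(x)-b_i(y)|^2\dd x\dd y<\infty$$
and both it and its transpose are uniformly bounded on the functions $\chi_Q\sum_Ep_E\overline{b_E}$, where the $p_E$ are polynomials of degree at most $n$.
\end{example}

\begin{example}
Let $B$ be a matrix symbol and let $\Sigma,\Lambda$ be arbitrary matrix weights, as in \cite{IPT22}. Take
$$v=\begin{pmatrix}\Sigma^{1/2}\\ B\Sigma^{1/2}\end{pmatrix},\qquad w=\begin{pmatrix}B^*\Lambda^{1/2}\\-\Lambda^{1/2}\end{pmatrix},$$
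and assume that both are locally square integrable. Then $U=\Lambda^{1/2}[B,T]\Sigma^{1/2}$. So Theorem \ref{general} characterizes the boundedness of $[B,T]$ from $L^2(\Sigma^{-1})$ to $L^2(\Lambda)$. The commutator is tested on the functions $\Sigma(p_0+B^*p_1)\chi_Q$, where $p_0,p_1$ are vector polynomials of degree at most $n$.
\end{example}

\begin{remark}
Theorems \ref{main1} and \ref{main2} also hold for Radon measures $\sigma,\lambda$, for the operator $f\mapsto T_b^m(f\sigma)$ from $L^2(\sigma)$ to $L^2(\lambda)$. Norms and testing constants are then taken uniformly over the truncations. One applies Theorems \ref{matrixT} and \ref{matrixH} directly, with
$$\mathrm d\rho=|b(x)-b(y)|^{2m}\dd\lambda(x)\dd\sigma(y).$$
For $m\ge1$ this measure always vanishes on the diagonal, so $\sigma$ and $\lambda$ may have common atoms.
\end{remark}

\begin{remark}\label{limits}
Our proofs use orthogonality throughout, and give no characterization of $L^p(\mu)\to L^q(\lambda)$ boundedness for other exponents. They also do not apply to the rough operators considered in \cite{LLO}. Finally, we do not know whether the powers of $x$ can be removed from \eqref{testb} for the Riesz transforms in dimensions $n\ge2$, as they can for $H$.
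\end{remark}

\end{document}
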